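\documentclass[11pt, leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{geometry}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Var}{Var}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\HC}{\mathbf H^n_{\mathbb C}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{On volumes and arithmeticity of complex hyperbolic orbifolds}
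\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex hyperbolic orbifold of large dimension is arithmetic if its Galois conjugates have real rank at most one and it is covered by a moduli space of abelian varieties with a fixed CM field and a fixed set of bad primes. The main step is an explicit bound on Toledo invariants and volumes that holds for every lattice.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a \textit{lattice} in $\PU(n,1)$, so that the complex hyperbolic orbifold $\Gamma\backslash\HC$ has finite volume. For $n\ge2$ the matrices of $\Gamma$ may be taken to have algebraic entries, and applying field embeddings to these entries produces the \textit{Galois conjugates} of $\Gamma$. The lattice is \textit{arithmetic} when its adjoint traces are algebraic integers and every conjugate that changes these traces lies in a compact group.

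Adeboye and Wei \cite{AW} bounded the volume of $\Gamma\backslash\HC$ from below by an explicit function of $n$. For arithmetic lattices much more is available, since volumes can be computed exactly \cite{Pra,ES}. The difference is due to the possible existence of nonarithmetic lattices. The published examples have $n\le3$, and it is an open problem whether there are any for $n\ge4$.

In this paper, we prove an arithmeticity theorem in large dimension. It concerns orbifolds that parametrize abelian varieties, as the nonarithmetic examples of Deligne and Mostow \cite{DM} do. Let $K$ be a CM field and let $N$ be a positive multiple of its discriminant. Roughly, a \textit{moduli model of type $(K,N)$} for a complex hyperbolic manifold is a family of abelian varieties over it, with multiplication by $K$, whose periods uniformize the manifold and whose Kodaira--Spencer map stays nondegenerate modulo every prime that does not divide $N$. Definition~\ref{model} gives the precise conditions. Let $\widetilde K$ be the Galois closure of $K$. Denote by $p(K,N)$ the least number such that every element of $\Gal(\widetilde K/\Q)$ is a Frobenius element at some prime $p\le p(K,N)$ with $p\nmid N$.

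\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in $\PU(n,1)$, each of whose Galois conjugates lies in $\PU(n,1)$ or $\PU(n+1)$. Suppose that a finite cover of $\Gamma\backslash\HC$ has a moduli model of type $(K,N)$. If
\[n\ge\big(2\cdot10^4\,[K:\Q]\;p(K,N)\big)^2,\]
then $\Gamma$ is arithmetic.
\end{theorem}

The orbifold may be closed or cusped, and its volume is unrestricted. The theorem does not settle the arithmeticity problem, because it assumes both the moduli model and the condition on the conjugates. The latter condition is automatic for $n=2$, and it holds for the two published nonarithmetic classes with $n=3$. The first corollary below shows that a nonarithmetic example of this kind in large dimension needs many bad primes. The second replaces the condition on the conjugates by one on the singular set.

\begin{corollary}\label{cor1}
For each CM field $K$ there is a constant $c_K>0$ with the following property. If a nonarithmetic lattice in $\PU(n,1)$ satisfies the hypotheses of Theorem~\ref{main}, other than the bound on $n$, then $N\ge\exp(c_K\sqrt n)$.
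\end{corollary}

\begin{corollary}\label{cor2}
In Theorem~\ref{main}, the condition on the Galois conjugates may be omitted if the stabilizer in $\Gamma$ of some point of $\HC$ acts irreducibly on the complex tangent space at that point.
\end{corollary}

The proof compares two estimates for one number. Let $\omega$ be the K\"ahler form of $\HC$. Let $f:\HC\to\HC$ be a holomorphic map that is equivariant for a homomorphism $\rho:\Gamma\to\PU(n,1)$, which need not be discrete or faithful. Its normalized \textit{Toledo invariant} is
\[\tau(f)=\int_{\Gamma\backslash\HC}f^*\omega\wedge\omega^{n-1}\Big/\int_{\Gamma\backslash\HC}\omega^n\ \in[0,1].\]
A moduli model provides such a map for each noncompact conjugate. Reduction modulo a good prime $p$ shows that, if $\Gamma$ is not arithmetic, the invariants of the maps that are not isometries add up to at least $1/p$. In the other direction we have the following bound, which involves no arithmetic hypothesis.

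\begin{theorem}\label{gap}
For every lattice $\Gamma<\PU(n,1)$ and every equivariant holomorphic map $f:\HC\to\HC$, either $f$ is an isometry or
\[\tau(f)\le\frac{4\cdot10^4}{\sqrt n}.\]
\end{theorem}

\begin{corollary}\label{cor3}
Let $\phi:M\to M'$ be a continuous map between closed complex hyperbolic $n$-manifolds, $n\ge2$. If $\phi$ is not homotopic to a covering, then
\[\Vol[M]\ge\Big(\frac{\sqrt n}{4\cdot10^4}\Big)^n\,|\deg\phi|\,\Vol[M'].\]
\end{corollary}

No attempt has been made to optimize the constants. Section~\ref{chs} contains pointwise estimates for holomorphic maps of the ball. Section~\ref{pun} combines them with the Casimir operator of $\PU(n,1)$ to prove Theorem~\ref{gap}. Theorem~\ref{main} is proved in Section~\ref{arith}, and Section~\ref{related} describes earlier work and the origin of the methods.

\section{Complex Hyperbolic Space}\label{chs}

We identify $\HC$ with the unit ball of $\C^n$, with Hermitian product $\lp z,w\rp=\sum z_i\overline{w_i}$. The group $G=\PU(n,1)$ is its group of biholomorphisms. We normalize
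\[\omega=-\frac{i}{2\pi}\,\partial\bar\partial\log(1-|z|^2).\]

Let $F$ be a holomorphic map from the ball to itself with $F(0)=0$. Write
\[F(z)=Az+Q(z,z)+\cdots,\]
where $A$ is linear and $Q=(Q^1,\dots,Q^n)$ is symmetric and bilinear. The symbol $\|\cdot\|$, applied to a matrix or tensor, denotes the Hilbert--Schmidt norm. Put
\[\delta(v)=|v|^2-|Av|^2,\qquad t=\tr A^*A,\qquad u=n-t.\]

\begin{lemma}\label{schwarz}
For all $v,w\in\C^n$,
\[|Q(v,v)|^2\le|v|^2\delta(v),\qquad|\lp Q(v,v),Av\rp|\le|v|\,\delta(v),\qquad|Q(v,w)|\le|v|\,|w|.\]
In particular, $\delta\ge0$ and $\|Q\|^2\le n^2$.
\end{lemma}

\begin{proof}
We may assume $|v|=|w|=1$. Parseval's identity for $\zeta\mapsto F(\zeta v)$ gives $|Av|^2+|Q(v,v)|^2\le1$, which is the first inequality. If $Av\ne0$, the function $\zeta^{-1}\lp F(\zeta v),Av/|Av|\rp$ is bounded by $1$ on the unit disc and has the value $|Av|$ at $0$. By the Schwarz--Pick lemma its derivative at $0$ has modulus at most $1-|Av|^2$. This gives the second inequality. The third follows from the first and the formula
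\begin{equation}\label{polar}
Q(v,w)=\frac12\int_{|\zeta|=1}\bar\zeta\,Q(v+\zeta w,v+\zeta w),
\end{equation}
where the circle has mass one, since the mean of $|v+\zeta w|^2$ is $2$.
\end{proof}

After unitary changes of coordinates in the source and the target, $A$ is diagonal with entries $a_i\ge0$. We write $\lambda_i=a_i^2$ and $\delta_i=1-\lambda_i$, so that $t=\sum\lambda_i$ and $u=\sum\delta_i$. The next estimate uses that the source and the target have the same dimension. Its constant does not depend on $n$.

\begin{prop}\label{quad}
$\|Q\|^2\le124\,u^2$.
\end{prop}

\begin{proof}
Order the coordinates so that $\delta_1\ge\dots\ge\delta_n$, and let $V_i$ be the span of $e_i,\dots,e_n$. Thus $\delta(v)\le\delta_i|v|^2$ on $V_i$. Put $\Phi(v_1,v_2,v_3)=\lp Q(v_1,v_2),Av_3\rp$.

Let $i\le j$. Let $v_1,v_2,v_3$ be unit vectors, one of which lies in $V_i$ and the other two in $V_j$. Consider $v=\sum s_k\zeta_kv_k$ with $|\zeta_k|=1$, where $s_k=s\in(0,1]$ for the vector in $V_i$ and $s_k=1$ for the other two. The Fourier coefficient of $\zeta_1\zeta_2\bar\zeta_3$ in $\Phi(v,v,v)$ is $2s\,\Phi(v_1,v_2,v_3)$. By Lemma~\ref{schwarz}, $|\Phi(v,v,v)|\le3\delta(v)$. Averaging over the $\zeta_k$,
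\[2s\,|\Phi(v_1,v_2,v_3)|\le3(s^2\delta_i+2\delta_j).\]
Take $s=(\delta_j/\delta_i)^{1/2}$, or let $s\to0$ if $\delta_j=0$. This gives $|\Phi(v_1,v_2,v_3)|\le\frac92(\delta_i\delta_j)^{1/2}$.

Now place $e_i$, $e_j$ and $e_k$ in the three slots of $\Phi$, in any one of the six possible ways. The bound just proved, applied to the slot of $e_k$, shows that the sum of $|\Phi|^2$ over $k\ge j$ is at most $\frac{81}4\delta_i\delta_j$. Hence
\[\sum_l\lambda_l\|Q^l\|^2=\|\Phi\|^2\le6\cdot\frac{81}4\sum_{i\le j}\delta_i\delta_j\le122\,u^2.\]

By (\ref{polar}) and Lemma~\ref{schwarz}, $|Q(v,w)|\le\delta_i^{1/2}$ for unit vectors $v,w\in V_i$. Therefore $\sum_{j\ge i}|Q^l(e_i,e_j)|^2\le\delta_i$, and $\|Q^l\|^2\le2u$ for every $l$. It follows that $\sum_l\delta_l\|Q^l\|^2\le2u^2$. Adding the two estimates completes the proof.
\end{proof}

\section{The Lie group $\PU(n,1)$}\label{pun}

Throughout this section $n\ge2$, $\Gamma$ is a lattice in $G$, $f$ is an equivariant holomorphic map, and $\tau=\tau(f)$. For $g\in G$, choose $\varphi\in G$ with $\varphi(f(g0))=0$, and put
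\[F=F_g=\varphi\circ f\circ g.\]
Up to a unitary transformation of the target, $F_g$ depends only on the coset $\Gamma g$. Thus $t$, $u$ and $\|Q\|$ are functions on $\Gamma\backslash G$. We write $\E$ for the integral against the invariant probability measure on $\Gamma\backslash G$. The $\lambda_i$ are the eigenvalues of $f^*\omega$ relative to $\omega$, so
\[\E\,t=n\tau.\]

\subsection{The Dirichlet Representation}

For $j\ge1$, let $P_j$ be the space of homogeneous polynomials of degree $j$ on $\C^n$. Declare the monomials to be orthogonal, with $\|z^\alpha\|^2=\alpha!/(j-1)!$. The reproducing kernel of $P_j$ is then $\lp z,w\rp^j/j$. If $M$ is a symmetric matrix, the element $\sum M_{lm}z_lz_m$ of $P_2$ has squared norm $2\|M\|^2$. The orthogonal sum $P=\bigoplus_{j\ge1}P_j$ is the space of polynomials modulo constants. Its completion is the M\"obius invariant Dirichlet space of the ball (see \cite{Zhu}).

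On $P$, consider the operators
\[D_i=\partial_i,\qquad E_{ij}=z_i\partial_j,\qquad E=\sum_iE_{ii}.\]
Here $D_i$ vanishes on $P_1$. A check on monomials shows that $E_{ij}^*=E_{ji}$ and $D_i^*=z_iE$, and that on $P_j$
\begin{equation}\label{scalars}
\sum_iD_iD_i^*=j(n+j),\qquad\sum_iD_i^*D_i=j(j-1),\qquad\sum_{i,k}E_{ik}E_{ki}=j(j+n-1).
\end{equation}

The Lie algebra $\mathfrak g$ of $G$ is spanned by the holomorphic vector fields $\sum(b_iD_i-\bar b_iD_i^*)$, $b\in\C^n$, together with the skew-Hermitian combinations of the $E_{ij}$. It therefore acts on $P$ by skew-adjoint operators. The operators $D_i$, $D_i^*$ and $E_{ij}$ form a basis of $\mathfrak g\otimes\C$. In this basis, a positive multiple of the \textit{Casimir element} is
\[\Omega=\sum_{i,j}E_{ij}E_{ji}+E^2-\sum_i(D_iD_i^*+D_i^*D_i).\]
By (\ref{scalars}), $\Omega$ acts on $P$ as zero.

Let $C_{jk}:P_k\to P_j$ send $h$ to the part of degree $j$ of $h\circ F$. This map is zero for $k>j$. Let $C_j=(C_{j1},C_{j2},\dots):P\to P_j$, and define
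\[T_{jl}=C_jC_l^*:P_l\to P_j.\]
The block matrix $T=(T_{jl})$ is the matrix of Taylor coefficients of
\[-\log\big(1-\lp F(z),F(w)\rp\big)=\sum_{k\ge1}\frac{\lp F(z),F(w)\rp^k}k,\]
which is the polarization of Calabi's \textit{diastasis} \cite{Cal} for $f^*\omega$. Each entry of $T$ is a smooth function on $\Gamma\backslash G$, and is bounded by the Cauchy estimates.

\begin{lemma}\label{deriv}
For $X\in\mathfrak g\otimes\C$, the derivative of $T$ along the left invariant vector field $X$ is $XT-TX$. Consequently, $\Omega$, as a differential operator, satisfies
\begin{equation}\label{casimir}
\tfrac12\,\Omega\cdot T=\sum_i(D_iTD_i^*+D_i^*TD_i)-\sum_{i,j}E_{ij}TE_{ji}-ETE.
\end{equation}
\end{lemma}

\begin{proof}
An element of $G$ changes $\log(1-\lp z,w\rp)$ by a function of $z$ plus a function of $\bar w$. Modulo such functions, the kernel of $T$ at $g$ is therefore $-\log(1-\lp f(gz),f(gw)\rp)$. For $X\in\mathfrak g$, replacing $g$ by $g\exp(sX)$ and differentiating gives $XT+TX^*=XT-TX$. The formula extends to $\mathfrak g\otimes\C$ by linearity. Apply it twice. The terms in which both factors stand on the same side of $T$ add up to zero, since $\Omega$ vanishes on $P$. The remaining terms give (\ref{casimir}).
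\end{proof}

In particular, all derivatives of the entries of $T$ are bounded, so the entries are smooth vectors of $L^2(\Gamma\backslash G)$.

\begin{lemma}\label{negative}
Every entry $\psi$ of $T$ satisfies $\E\big[(\Omega\psi)\bar\psi\big]\le0$.
\end{lemma}

\begin{proof}
The operator $\Omega$ is essentially self-adjoint on smooth vectors. Let $\Pi$ be its spectral projection for the interval $(0,\infty)$. It commutes with $G$. The block $T_{11}$ represents the form $f^*\omega$, so $\Pi T_{11}$ also represents a square integrable $(1,1)$-form, whose components are smooth vectors. By Kuga's lemma \cite[II.2.5]{BW}, a positive multiple of $-\Omega$ acts on such forms as the Hodge Laplacian, which is nonnegative. Hence $\Pi T_{11}=0$.

By Lemma~\ref{deriv}, the derivative of $T_{jl}$ along $D_i$ is $D_iT_{j+1,l}-T_{j,l-1}D_i$, where $T_{j0}=0$. The $D_i$ have no common kernel on $P_{j+1}$, and $T_{lj}=T_{jl}^*$. By induction on $j+l$, every entry of $T$ is a linear combination of derivatives of entries of $T_{11}$. It is therefore annihilated by $\Pi$.
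\end{proof}

\subsection{Two Integral Inequalities}

Define a nonnegative operator on $P_1$ by
\[R=\sum_iD_iT_{22}D_i^*.\]
By (\ref{scalars}), $\tr R=2\tr T_{22}$.

\begin{prop}\label{first}
We have $\E\tr R=n(n+1)\tau$ and $4\,\E\|Q\|^2\ge\E[tu]$.
\end{prop}

\begin{proof}
The $(1,1)$ block of (\ref{casimir}) has trace $\tr R-(n+1)t$. A derivative has mean zero, which proves the first assertion. We have $\|C_{21}\|^2=2\|Q\|^2$ and $\|C_{22}\|^2=\sum_{i\le j}\lambda_i\lambda_j$. Thus $\tr R=4\|Q\|^2+t^2+\sum\lambda_i^2$, and
\[4\,\E\|Q\|^2=\E\Big[(n+1)t-t^2-\sum_i\lambda_i^2\Big]=\E\Big[tu+\sum_i\lambda_i\delta_i\Big].\qedhere\]
\end{proof}

The next inequality is the main estimate of the paper.

\begin{prop}\label{second}
$\E\big[\,t\,\|Q\|^4\big]\le12\,n^3(n+1)\,\tau$.
\end{prop}

\begin{proof}
Multiply the $(2,2)$ block of (\ref{casimir}) by $T_{22}$ and take the trace. By Lemma~\ref{negative}, the result has nonpositive mean. We have
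\[\tr(T_{22}D_iT_{33}D_i^*)=\|C_2^*D_iC_3\|^2\ge\|C_{21}^*D_iC_{32}\|^2,\qquad\tr(T_{22}D_i^*T_{11}D_i)\ge0.\]
On $P_2$ we have $E_{ij}=D_i^*D_j$, so that $\sum_{i,j}\tr(T_{22}E_{ij}T_{22}E_{ji})=\|R\|^2$. Therefore
\begin{equation}\label{star}
\E\sum_i\|C_{21}^*D_iC_{32}\|^2\le\E\big[\|R\|^2+4\|T_{22}\|^2\big].
\end{equation}

We bound the integrand on the left from below. The computation is pointwise, so we may take $A$ diagonal. Let $q_m=Q^m(z,z)$, and let $S=C_{21}^*C_{21}$. For $h=\sum M_{lm}z_lz_m$ with $M$ symmetric,
\[C_{32}h=2\sum_{l,m}M_{lm}a_lz_lq_m.\]
By the product rule,
\[D_iC_{32}=a_iC_{21}D_i+Z_i,\qquad\text{where}\qquad Z_ih=2\sum_{l,m}M_{lm}a_lz_l\,\partial_iq_m.\]
Since $D_iD_i^*\ge I$ on $P_1$, the first term contributes
\[\sum_i\|a_iSD_i\|^2\ge t\,\|S\|^2.\]
For the second term, $\lp Z_ih,q_k\rp=2\sum_{l,m}M_{lm}a_l\lp\partial_iq_m,\partial_lq_k\rp$. Since $a_l\le1$ and $\|h\|^2=2\|M\|^2$, the Cauchy--Schwarz inequality gives
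\[\sum_i\|C_{21}^*Z_i\|^2\le2\sum_{i,m,l,k}|\lp\partial_iq_m,\partial_lq_k\rp|^2=2\,\Big\|\sum_iD_iC_{21}C_{21}^*D_i^*\Big\|^2\le2\|R\|^2.\]
The last step holds because $0\le C_{21}C_{21}^*\le T_{22}$. Using $\|x+y\|^2\ge\frac12\|x\|^2-\|y\|^2$ in (\ref{star}), we obtain
\begin{equation}\label{starstar}
\E\big[\,t\,\|S\|^2\big]\le\E\big[6\|R\|^2+8\|T_{22}\|^2\big].
\end{equation}

It remains to bound the operator norms of $T_{22}$ and $R$. The operator $C_{22}$ is a contraction. Let $\ell=\sum b_lz_l$ with $|b|=1$. By Lemma~\ref{schwarz}, the matrix $\sum b_lQ^l$ has operator norm at most $1$, so $\|C_{21}\ell\|^2\le2n$. Hence $T_{22}\le(2n+1)I\le3nI$. By the same lemma and (\ref{scalars}),
\[\lp R\ell,\ell\rp=\sum_i\|C_{21}^*D_i^*\ell\|^2+\sum_i\|C_{22}^*D_i^*\ell\|^2\le4\sum_i|Q(e_i,\bar b)|^2+(n+1)\le6n.\]
Thus the right side of (\ref{starstar}) is at most
\[\E\big[36n\tr R+24n\tr T_{22}\big]=48\,n^2(n+1)\tau.\]
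Finally, $S$ acts on a space of dimension $n$, so $\|S\|^2\ge(\tr S)^2/n=4\|Q\|^4/n$.
\end{proof}

\subsection{The Toledo Invariant}

The Hodge index theorem shows that $t$ is concentrated near its mean.

\begin{lemma}\label{variance}
$\Var t=\E\,t^2-n^2\tau^2\le n\tau(1-\tau)$.
\end{lemma}

\begin{proof}
Passing to a subgroup of finite index, we may assume that $M=\Gamma\backslash\HC$ is a manifold. The form $\eta=f^*\omega$ is closed and bounded. It is therefore the sum of an $L^2$ harmonic form $\eta_0$ and an $L^2$ limit of differentials of compactly supported forms. By Stokes' theorem, $\int\eta^k\wedge\omega^{n-k}=\int\eta_0^k\wedge\omega^{n-k}$ for $k=1,2$. The trace of $\eta_0$ is an $L^2$ harmonic function on a complete manifold, hence constant. Thus $\eta_0=\tau\omega+\eta_1$, where $\eta_1$ is a primitive real $(1,1)$-form. Since $\eta_1^2\wedge\omega^{n-2}\le0$ pointwise,
\[\frac{\E\big[t^2-\sum\lambda_i^2\big]}{n(n-1)}=\frac{\int\eta^2\wedge\omega^{n-2}}{\int\omega^n}\le\tau^2.\]
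The lemma follows, because $\sum\lambda_i^2\le t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
If $\tau=1$, then every $\lambda_i$ equals $1$ everywhere. So $f$ is a local isometry of $\HC$, and hence an isometry. Otherwise, put $\theta=1-\tau>0$. We may assume $n\ge1000$, since the bound is trivial for smaller $n$. By Proposition~\ref{first} and Lemma~\ref{variance},
\begin{equation}\label{lower}
4\,\E\|Q\|^2\ge n^2\tau\theta-\Var t\ge n(n-1)\tau\theta.
\end{equation}

We first show that $\tau$ is not close to $1$. By Proposition~\ref{quad} and Lemma~\ref{variance},
\[4\,\E\|Q\|^2\le496\,\E\,u^2\le496\,(n^2\theta^2+n\tau\theta).\]
Comparing with (\ref{lower}) and dividing by $n\theta$ gives $(n-497)\tau\le496\,n\theta$. Hence $\tau\le992\,\theta$, and
\begin{equation}\label{theta}
\theta\ge10^{-3}.
\end{equation}

If $(n-1)\tau^2<32$ there is nothing more to prove, so assume the opposite. Let $Y\subset\Gamma\backslash G$ be the set where $t\ge n\tau/2$. By Chebyshev's inequality, its complement has measure at most $4\theta/(n\tau)$. Since $\|Q\|^2\le n^2$, inequality (\ref{lower}) gives
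\[\E\big[\mathbf 1_Y\|Q\|^2\big]\ge\frac{n(n-1)\tau\theta}4-\frac{4n\theta}\tau\ge\frac{n(n-1)\tau\theta}8.\]
By the Cauchy--Schwarz inequality and Proposition~\ref{second},
\[\frac{n\tau}2\Big(\frac{n(n-1)\tau\theta}8\Big)^2\le\E\big[\,t\,\|Q\|^4\big]\le12\,n^3(n+1)\tau.\]
Thus $\tau^2\theta^2\le1536(n+1)/(n-1)^2\le1600/n$. Together with (\ref{theta}), this proves the theorem.
\end{proof}

We record a form of the Khovanskii--Teissier inequalities. For ample classes it follows from the log-concavity of $k\mapsto\beta^k\alpha^{n-k}$ \cite[Section 1.6]{Laz}, and for nef classes by passing to a limit.

\begin{lemma}[Khovanskii, Teissier]\label{KT}
Let $\alpha$ and $\beta$ be nef classes on a projective variety of dimension $n$, with $\alpha^n>0$. Put $s=\beta\alpha^{n-1}/\alpha^n$. Then $\beta^{k+1}\alpha^{n-k-1}\le s\,\beta^k\alpha^{n-k}$ for $0\le k<n$.
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor3}]
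We may assume $\deg\phi\ne0$. By Siu's theorem \cite{Siu}, $\phi$ is homotopic to a holomorphic or antiholomorphic map. Conjugating the complex structure of $M'$ if necessary, we take it to be holomorphic. Its lift $f$ is not an isometry. Lemma~\ref{KT}, with $\alpha=[\omega]$ and $\beta=[f^*\omega]$, gives
\[\frac{|\deg\phi|\Vol[M']}{\Vol[M]}=\frac{\beta^n}{\alpha^n}\le\tau(f)^n.\]
Now apply Theorem~\ref{gap}.
\end{proof}

\section{The Arithmeticity of Complex Hyperbolic Orbifolds}\label{arith}

We first define moduli models and state the facts about Hodge bundles that are needed. The second subsection extracts an inequality between intersection numbers from a single good prime. In the third, that inequality is set against Theorem~\ref{gap}.

\subsection{Moduli Models}

Let $K'\subset\C$ be a number field containing $\widetilde K$, and put $\cO=\cO_{K'}[1/N]$. Let $\cA$ be a semiabelian scheme with an action of $\cO_K$, over an $\cO$-scheme. Its \textit{Hodge bundle} $\cW$ is the bundle of invariant one-forms. Where $\cA$ is abelian, $\cW$ is a subbundle of the de Rham bundle $\cH=H^1_{dR}(\cA)$. Since the discriminant of $K$ divides $N$, these bundles split into eigenbundles,
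\[\cW=\bigoplus_\sigma\cW_\sigma,\qquad\cH=\bigoplus_\sigma\cH_\sigma,\]
indexed by the embeddings $\sigma:K\to K'$. Let $r_\sigma$ be the rank of $\cW_\sigma$.

\begin{definition}\label{model}
Let $M$ be a complex hyperbolic manifold of finite volume and dimension $n\ge2$. A \textbf{moduli model of type $(K,N)$} for $M$ consists of a field $K'$ as above, a flat projective $\cO$-scheme $\cX$, a semiabelian scheme $\cA\to\cX$ with an action of $\cO_K$, and an embedding $\iota:K\to K'$, subject to the following conditions.
\begin{enumerate}
\item The complex fiber of $\cX$ is a smooth compactification of $M$ by a normal crossing divisor, which is empty if $M$ is closed. Over $M$, the scheme $\cA$ is abelian of dimension $(n+1)[K:\Q]/2$, and has a polarization whose Rosati involution is complex conjugation on $K$.
\item We have $r_\iota=1$, and the period map of $\cW_\iota\subset\cH_\iota$ is the uniformization of $M$.
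\item There is an open set $\cU\subset\cX$, smooth over $\cO$ and dense in every fiber, over which $\cA$ is abelian and the Kodaira--Spencer map
\[\cW_\iota\otimes T_{\cU/\cO}\to\cH_\iota/\cW_\iota\]
is surjective.
\end{enumerate}
\end{definition}

Condition (3) is the assumption of good reduction. A family over a number field that satisfies (1) and (2) spreads out to a moduli model for some $N$. No restriction is placed on $K'$. Models of a single type exist in every dimension. For example, the unitary Shimura varieties of level $15$ attached to the form $\operatorname{diag}(1,\dots,1,-(1+\sqrt5)/2)$ over $\Q(\zeta_5)$ have models with $N=30$ (see \cite{Lan}).

Fix a moduli model. The group $\pi_1(M)$ acts on the first rational cohomology of a fiber of $\cA$. This is a $K$-vector space of dimension $n+1$, with an invariant $\cO_K$-lattice and an invariant Hermitian form. At the embedding $\sigma$ the form has signature $(r_\sigma,n+1-r_\sigma)$ up to sign, and $r_\sigma+r_{\bar\sigma}=n+1$. Let $\rho_\sigma$ be the resulting projective unitary representation. Then $\rho_\iota$ is the inclusion of $\pi_1(M)$ in $\PU(n,1)$, and the $\rho_\sigma$ are its Galois conjugates. The condition on the conjugates in Theorem~\ref{main} means that
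\begin{equation}\label{rankone}
r_\sigma\in\{0,1,n,n+1\}\quad\text{for every }\sigma.
\end{equation}

If $r_\sigma=1$, the period map of $\cW_\sigma\subset\cH_\sigma$ is a $\rho_\sigma$-equivariant holomorphic map
\[f_\sigma:\HC\to\HC,\]
and the Chern form of the Hodge metric on $\cW_\sigma$ is $f_\sigma^*\omega$. For every $\sigma$, the bundles $\cW_\sigma$ and $\cW_{\bar\sigma}$ have the same first Chern form, since $\cH_\sigma/\cW_\sigma$ is dual to $\cW_{\bar\sigma}$. This form is zero if $r_\sigma$ is $0$ or $n+1$.

We use three known results on Hodge bundles. For the first two, note that over $\C$ the monodromy along the boundary is unipotent and $\cW$ is the canonical extension, because $\cA$ is semiabelian \cite{FC}.
\begin{itemize}
\item[(a)] Intersection numbers of the classes $c_1(\cW_\sigma)$ on $\cX(\C)$ equal the integrals over $M$ of the corresponding products of Chern forms \cite[Section 5]{CKS}, \cite[Section 5]{Kol}.
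\item[(b)] On $\cX(\C)$ the bundle $\cW$, and hence each summand $\cW_\sigma$, is nef \cite{Kaw}.
\item[(c)] For a generically abelian semiabelian scheme over a normal projective variety, in any characteristic, a positive power of $\det\cW$ is generated by global sections \cite[Chapter IX]{MB}, \cite[Section V.2]{FC}.
\end{itemize}

\subsection{A Partial Hasse Invariant}

\begin{prop}\label{hasse}
Let $\sigma$ be an embedding with $r_\sigma=1$. Let $\mathfrak p$ be a prime of $\cO$, of residue characteristic $p$, such that $\sigma(x)^p\equiv\iota(x)\pmod{\mathfrak p}$ for all $x\in\cO_K$. Then, on $\cX(\C)$,
\[\big(p\,c_1(\cW_\sigma)-c_1(\cW_\iota)\big)\cdot c_1(\cW)^{n-1}\ge0.\]
\end{prop}

\begin{proof}
Let $X$ be the fiber of $\cX$ at $\mathfrak p$, and let $\mathrm{Fr}$ be its absolute Frobenius. The Verschiebung of $\cA$ induces an $\cO_K$-linear map $\cW\to\mathrm{Fr}^*\cW$ on $X$. The ring $\cO_K$ acts on $\mathrm{Fr}^*\cW_\sigma$ through $\sigma^p=\iota$. The $\iota$-component of the map is therefore a homomorphism of line bundles
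\[h:\cW_\iota\to\mathrm{Fr}^*\cW_\sigma=\cW_\sigma^{\otimes p}.\]

We claim that $h$ does not vanish identically on any component of $X$. On $X\cap\cU$, it is the restriction of a surjection $\cH_\iota\to\mathrm{Fr}^*\cW_\sigma$. The kernel $\mathcal K$ of this surjection is the $\iota$-component of the conjugate filtration, so it is preserved by the Gauss--Manin connection \cite{Katz}. Suppose that $h$ vanishes on a nonempty open subset of $X\cap\cU$. There $\cW_\iota\subset\mathcal K$, so the Kodaira--Spencer map has image in the proper subbundle $\mathcal K/\cW_\iota$ of $\cH_\iota/\cW_\iota$. This contradicts condition (3), and the claim follows.

Thus $p\,c_1(\cW_\sigma)-c_1(\cW_\iota)$ is effective on each component of $X$. By (c), applied to the normalization, $c_1(\cW)$ is nef on each component. This proves the inequality on $X$. Intersection numbers of line bundles are constant in the flat projective family $\cX$.
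\end{proof}

\subsection{Main Result}

We recall the statement before giving the proof.

\medskip
\noindent{\bf Theorem~\ref{main}}\quad{\sl Let $\Gamma$ be a lattice in $\PU(n,1)$, each of whose Galois conjugates lies in $\PU(n,1)$ or $\PU(n+1)$. Suppose that a finite cover of $\Gamma\backslash\HC$ has a moduli model of type $(K,N)$. If $n\ge\big(2\cdot10^4\,[K:\Q]\;p(K,N)\big)^2$, then $\Gamma$ is arithmetic.}

\begin{proof}
Let $M$ be the finite cover. There are at most $[K:\Q]/2$ embeddings $\sigma$ with $r_\sigma=1$. Let $\Sigma_0$ be the set of those for which $f_\sigma$ is an isometry, and let $\Sigma_1$ be the set of the others. Note that $\iota\in\Sigma_0$. We show that $\Sigma_1$ is empty. Put
\[\alpha=c_1(\cW_\iota),\qquad\beta=\sum_{\sigma\in\Sigma_1}c_1(\cW_\sigma),\qquad\mu=|\Sigma_0|\,\alpha+\beta.\]
These classes are nef, by (b). By (a) and (\ref{rankone}), the class $c_1(\cW)$ may be replaced by $2\mu$ in intersection numbers. By (a) and Theorem~\ref{gap},
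\begin{equation}\label{small}
s=\frac{\beta\alpha^{n-1}}{\alpha^n}=\sum_{\sigma\in\Sigma_1}\tau(f_\sigma)<\frac{[K:\Q]}2\cdot\frac{4\cdot10^4}{\sqrt n}\le\frac1{p(K,N)}.
\end{equation}

Suppose that $\sigma\in\Sigma_1$. Some element of $\Gal(\widetilde K/\Q)$ carries $\sigma$ to $\iota$. It is the Frobenius element of a prime of $\widetilde K$ over a rational prime $p\le p(K,N)$ with $p\nmid N$. Any prime of $K'$ above it satisfies the hypothesis of Proposition~\ref{hasse}. Hence
\[\alpha\mu^{n-1}\le p\,c_1(\cW_\sigma)\,\mu^{n-1}\le p\,\beta\mu^{n-1}\le ps\,\alpha\mu^{n-1}.\]
For the last inequality, expand $\mu^{n-1}$ and apply Lemma~\ref{KT} to each term. Since $\alpha\mu^{n-1}\ge\alpha^n>0$, we get $ps\ge1$. This contradicts (\ref{small}).

So $\Sigma_1$ is empty, and $\rho_\sigma$ is conjugate to $\rho_\iota$ whenever $r_\sigma=1$. For $\gamma\in\pi_1(M)$, let $x_\gamma\in\cO_K$ be its trace over $K$, and put $y_\gamma=x_\gamma\bar x_\gamma-1$. Then $\tr\Ad\rho_\sigma(\gamma)=\sigma(y_\gamma)$ for every $\sigma$. The adjoint traces are thus algebraic integers, and the field $k$ generated by the $y_\gamma$ is totally real. If the Hermitian form is indefinite at $\sigma$, then $r_\sigma=1$ or $r_{\bar\sigma}=1$, so $\sigma$ agrees with $\iota$ on $k$. Every other embedding of $k$ therefore gives a compact group. By the criterion of Mostow and Vinberg \cite[Corollary 12.2.8]{DM}, recalled at the start of the introduction, $\pi_1(M)$ is arithmetic. Hence so is $\Gamma$.
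\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
By the definition of $p(K,N)$, there is a conjugacy class in $\Gal(\widetilde K/\Q)$ such that every prime $p<p(K,N)$ with Frobenius in that class divides $N$. By the Chebotarev density theorem, the product of the primes below $x$ in a given class grows exponentially with $x$. Since $N\ge3$, it follows that $p(K,N)\le C_K\log N$ for a constant $C_K$. By Theorem~\ref{main}, $\sqrt n<2\cdot10^4\,[K:\Q]\,C_K\log N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Let $K^+$ be the maximal totally real subfield of $K$, and let $\mathbf G$ be the projective unitary group over $K^+$ of the invariant Hermitian form. The group $\Gamma$ normalizes a subgroup of finite index in $\pi_1(M)$, which is a Zariski dense subgroup of $\mathbf G(K^+)$. Since $\mathbf G$ is adjoint, $\Gamma\subset\mathbf G(K^+)$.

The preimage in $\mathrm{SL}(n+1,\C)$ of the given stabilizer is a finite group. It acts as the sum of an irreducible representation of dimension $n$ and a character, and the same holds for each of its Galois conjugates. For any invariant nondegenerate Hermitian form, the two summands are orthogonal and each is definite, by Schur's lemma. This proves (\ref{rankone}).
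\end{proof}

\section{Volume Bounds and Arithmeticity Criteria}\label{related}

This section places the results among earlier work, and records the sources of the ideas used above.

\subsection{Complex Hyperbolic Orbifolds}

The bound of Adeboye and Wei \cite{AW} applies to every discrete group, and it tends to zero rapidly with the dimension. Emery and Stover \cite{ES} used Prasad's formula \cite{Pra} to find the smallest cusped arithmetic orbifolds, whose volumes grow superexponentially. Theorem~\ref{main} brings the orbifolds that it covers within reach of Prasad's formula. We do not improve the bound of \cite{AW} for an arbitrary orbifold.

\subsection{Nonarithmetic Lattices}

Examples for $n=2$ are due to Mostow \cite{Mos}, Deligne and Mostow \cite{DM}, Deraux, Parker and Paupert \cite{DPP}, and Yu \cite{Yu}. The two classes for $n=3$ come from \cite{DM} and \cite{Der}. The Deligne--Mostow lattices were related to families of abelian varieties by Cohen and Wolfart \cite{CW}. For lattices in general, integrality rests on work of Esnault and Groechenig \cite{EG}. Bader, Fisher, Miller and Stover \cite{BFMS} and Baldi and Ullmo \cite{BU} proved that infinitely many maximal complex totally geodesic subvarieties force arithmeticity. That criterion holds in every dimension $n\ge2$. Ours needs no subvarieties, but requires the dimension to be large.

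\subsection{The Toledo Invariant}

The rigidity of representations with maximal Toledo invariant is due to Corlette \cite{Cor} for uniform lattices, and to Burger and Iozzi \cite{BI} and Koziarz and Maubon \cite{KoM} for nonuniform ones. Theorem~\ref{gap} excludes, for holomorphic maps in equal dimensions, the whole interval $(4\cdot10^4/\sqrt n,\,1)$. Kappes and M\"oller \cite{KM} identified the numbers $\tau(f_\sigma)$ with Lyapunov exponents and computed them for the Deligne--Mostow lattices. Two of their values for $n=2$ are $5/17$ and $7/22$.

The idea of combining the Schwarz lemma with intersection numbers of $\omega-f^*\omega$ goes back to Cao and Mok \cite{CM}. Proposition~\ref{first} is the usual Bochner formula for a holomorphic map. The proof of Proposition~\ref{second} groups a quartic expression in two ways and uses positivity in each. This is the principle of the conformal bootstrap, applied to hyperbolic surfaces by Kravchuk, Maz\'a\v c and Pal \cite{KMP}.

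\subsection{Reduction Modulo a Prime}

Partial Hasse invariants were introduced by Goren \cite{Gor} for Hilbert modular varieties. Bogo and Li \cite{BL} study them on nonarithmetic curves in such varieties, which is the closest antecedent of Proposition~\ref{hasse}. Reduction modulo $p$ was used by Moonen \cite{Moo}, following de Jong and Noot, to decide which families of cyclic covers of the line give Shimura varieties.

Two points limit the present method. It gives no information at a prime where the Kodaira--Spencer map degenerates along a component of the fiber. It also does not treat conjugates of real rank at least two, to which neither Theorem~\ref{gap} nor Proposition~\ref{hasse} applies.

\end{document}
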